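\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,xspace}
\usepackage[ruled,lined,linesnumbered,noend]{algorithm2e}

\newcommand{\sssp}{\textsc{Sssp}\xspace}
\newcommand{\Alg}{\textsc{Block-Stepping}\xspace}
\newcommand{\ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\blk}{\operatorname{blk}}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}

\begin{document}
\title{Deterministic Parallel Shortest Paths Using Block Stepping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exact single-source shortest paths (\sssp) in a sparse graph can be computed
with nearly linear work and polynomially sublinear depth, but the known
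algorithms that do so are randomized. The deterministic ones, including
\textsc{Radius-Stepping} and its successors, pay a factor of at least $\rho$ in
work to save a factor of $\rho$ in depth, even for breadth-first search.

We describe \Alg, a deterministic algorithm that escapes this tradeoff. For
every fixed $\eps>0$, it solves \sssp on an undirected graph with $n$ vertices,
$m$ edges and integer weights at most $L$ in $O(mn^{\eps}\log L)$ work and
$O((n^4m)^{1/6}n^{\eps}\log L)$ depth, preprocessing included. The depth is
$O(n^{5/6+\eps}\log L)$ on sparse graphs. Together with a known algorithm for
denser graphs, this gives depth $O(n^{7/8+\eps}\log L)$ at every density. The
main ingredient is a deterministic hopset construction for acyclic graphs, in
which an algorithmic multipartite Dilworth theorem replaces random sampling.
\end{abstract}

\section{Introduction}

Given a graph $G=(V,E,w)$ with $n$ vertices, $m$ edges and nonnegative weights,
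and a source $s$, the single-source shortest path problem (\sssp) asks for the
distance from $s$ to every vertex. Dijkstra's algorithm~\cite{Dijk} takes
$\ot(m)$ time, but it settles the vertices one after another. A parallel
algorithm should keep its work close to this bound while making its depth much
smaller than $n$.

The \textsc{Radius-Stepping} algorithm of Blelloch, Gu, Sun and
Tangwongsan~\cite{BGST} does this for undirected graphs by joining every vertex
to its $\rho$ nearest vertices. The preprocessing takes $O(m\log n+n\rho^2)$
work. Each source then costs $O((m+n\rho)\log n)$ work, counting the added edges,
and $O(\frac n\rho\log n\log\rho L)$ depth, where the nonzero weights lie in
$[1,L]$. Shi and Spencer~\cite{SS} obtain depth $\ot(n/\rho)$ with
$\ot(m+n\rho^2)$ or $\ot(m\rho+\rho^3)$ work, independently of $L$. Recently,
Hair, Li, Li and Zhang~\cite{HLLZ} matched the first of these bounds on directed
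graphs, up to $n^{o(1)}$ factors. In all of these results the product of work and
depth is $\Omega(n^2)$. On a sparse graph, therefore, any polynomial gain in depth
costs at least as large a factor in work.

Randomization removes this obstacle when the weights are integers. Building on
Fineman's reachability algorithm~\cite{Fin}, Cao and Fineman~\cite{CF} and
Rozho\v{n} et al.~\cite{RHMGZ} achieve $\ot(m\log L)$ work and
$n^{1/2+o(1)}\log L$ depth. To our knowledge, no deterministic algorithm was known
to combine work close to linear with depth $n^{1-c}$ on sparse graphs, for a fixed
$c>0$, even when the graph is undirected and unweighted.

\medskip
\noindent\textbf{Our Contributions:} We give such an algorithm for weighted
undirected graphs.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. Let $G$ be a connected undirected graph with $n$ vertices, $m$
edges and weights in $\{0,\dots,L\}$, where $L\ge2$. Exact \sssp on $G$ can be
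solved deterministically in $O(mn^{\eps}\log L)$ work and
\[
O\bigl(\min\{(n^4m)^{1/6},\,n^{7/8}\}\cdot n^{\eps}\log L\bigr)
\]
depth, including all preprocessing.
\end{theorem}

The gain in depth does not vanish as $\eps\to0$. For $m=O(n)$, polynomially
bounded $L$ and a work budget of about $n^{1+\eps}$, the best earlier tradeoff
gives depth about $n^{1-\eps}$, and Theorem~\ref{thm:main} gives about
$n^{5/6+\eps}$. The theorem is a polynomial improvement whenever
$m\le n^{5/4-\Omega(1)}$; for $m\ge n^{5/4}$ we simply call~\cite{HLLZ}.
The advance is for deterministic algorithms and integer weights. The randomized
depth bounds remain smaller, and we do not improve the bounds for arbitrary real
weights.

Our algorithm \Alg (Section~\ref{sec:algo}) works on an acyclic graph whose
topological order is known. It cuts the order into blocks, adds shortcuts to all
blocks at once, and searches the whole graph coarsely. It then repairs the result
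inside the blocks to obtain a valid lower bound on every distance. Repeating this
step makes the lower bounds exact. Two features make the shortcuts easier to
find: they may be computed sequentially, since blocks are small, and they may
stretch distances by $n^{\eps}$. An undirected graph reduces to the acyclic case
because the current lower bounds supply an order.

Section~\ref{sec:short} constructs the shortcuts. Instead of sampling pivots, we
look for $K$ large vertex sets such that a light path either cannot pass near two
of them, or can jump from one to the other through a pivot. After covering most
of the graph by such families, we can confine every light path to about a $1/K$
fraction of the vertices, and recurse.

\section{Preliminaries}

We use the deterministic PRAM with words of $O(\log nL)$ bits, and measure
\defn{work} and \defn{depth} as usual. Sorting, prefix sums and batched operations
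on search trees~\cite{PVW} take nearly linear work and polylogarithmic depth.
The notation $\ot$ hides polylogarithmic factors. Hidden constants, and the
exponents of these factors, may depend on $\eps$. We assume that the input is
larger than a constant depending on $\eps$.

An undirected edge is treated as two opposite arcs. Among parallel arcs we keep
only the lightest. The \defn{size} $|G|$ is the number of vertices plus the number
of arcs. We write $d(u,v)$ for distance, and $d(X,Y)$ for the least distance from
a vertex of $X$ to a vertex of $Y$. An \defn{ordered DAG} is a directed acyclic
graph given together with a topological order. In it, $X<Y$ means that every
vertex of $X$ precedes every vertex of $Y$.

\begin{definition}[Hopset]
A \defn{shortcut} is an added arc $(u,v)$ whose weight is finite and at least
$d(u,v)$. A set of shortcuts is an \defn{$(\alpha,h)$-hopset} if, once it is added,
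every pair with $d(u,v)<\infty$ is joined by a path with at most $h$ arcs and weight
at most $\alpha\,d(u,v)$.
\end{definition}

\begin{definition}[Potential and gap]
A \defn{potential} is an integer function $\pi$ on $V$ with $\pi(s)=0$ such that
every \defn{reduced weight} $w_\pi(u,v)=w(u,v)+\pi(u)-\pi(v)$ is nonnegative.
Reduced distances are $d_\pi(u,v)=d(u,v)+\pi(u)-\pi(v)\ge0$. The \defn{gap} of $\pi$
is $\max_v d_\pi(s,v)$.
\end{definition}

A potential with gap $0$ equals $d(s,\cdot)$. Since weights are integers, for any
real function $\psi$ with $\psi(s)=0$,
\begin{equation}\label{eq:round}
\psi(v)\le\psi(u)+w_\pi(u,v)\ \text{ on all arcs}
\quad\Longrightarrow\quad \pi+\lceil\psi\rceil\ \text{ is a potential.}
\end{equation}

We use three known results. All three algorithms are deterministic.

\begin{fact}[van den Brand et al.~\cite{MCF}]\label{fact:flow}
In a network of size $x$ whose capacities and costs are integers of absolute value
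$x^{O(1)}$, an integral minimum-cost circulation can be found in $x^{1+o(1)}$
sequential time.
\end{fact}

\begin{fact}[Elkin and Matar~\cite{EM}]\label{fact:em}
Let $G$ be connected and undirected with weights in $[1,n^{O(1)}]$, and let
$0<\delta<1/10$ with $1/\delta=O(\log n)$. For every fixed $\eps>0$, a
$(1+\delta,\beta)$-hopset with $\beta=\polylog n$ can be computed in $O(mn^\eps)$
work and $\polylog n$ depth.
\end{fact}

\begin{fact}[Hair et al.~\cite{HLLZ}]\label{fact:dense}
For any $\rho\in[1,n]$, \sssp with nonnegative weights can be solved in
$O(m^{1+o(1)}+n^{1+o(1)}\rho^2)$ work and $\ot(n/\rho)$ depth.
\end{fact}

\section{The Block-Stepping Algorithm}\label{sec:algo}

We first present the algorithm for ordered DAGs and bound its number of steps.
We then bound its work and depth, and finally apply it to undirected graphs.

Let the DAG have $N$ vertices, $M$ arcs and integer weights in $[0,W]$, where
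$1\le W\le N^{O(1)}$. We may delete the vertices that precede $s$. We may also
assume that $s$ reaches every vertex, by adding arcs from $s$ that are heavier than
any path.

Set $k=\lceil(N^2/M)^{5/6}\rceil$. We cut the order into $b\le3N/k$ intervals,
called \defn{blocks}, each with at most $k$ vertices and size $O(kM/N)$. To do so,
give each vertex a load equal to its in-degree plus $M/N$. Put two vertices in the
same block if the total loads preceding them lie in the same interval
$[j\,kM/N,(j+1)\,kM/N)$. The loads sum to $2M$, which bounds $b$. Each load is at
least $M/N$, so a block has at most $k$ vertices. Its last vertex receives fewer
than $k$ arcs from within the block, and the others receive fewer than $kM/N$ in
total. Let $\blk(v)\in\{0,\dots,b-1\}$ be the index of the block of $v$. Note that a
path between two vertices of a block stays in that block.

Put $\alpha=\lceil N^\eps\rceil$ and $h=\min\{k,\lceil k^{4/5}N^\eps\rceil\}$.
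Theorem~\ref{thm:hop} in the next section computes an $(\alpha,h)$-hopset of a block
sequentially, in time $O(N^\eps)$ times the size of the block.
Algorithm~\ref{alg:main} uses it once per block in each \defn{step} (an iteration of
the while loop). The values $f/\alpha$ found by the search in
Line~\ref{l:f} need not form a potential. Line~\ref{l:g} repairs them inside the
blocks, and the term subtracted in Line~\ref{l:pi} repairs them between blocks.

\begin{algorithm}[t]
\caption{The \Alg Algorithm.}\label{alg:main}
\DontPrintSemicolon
\KwIn{An ordered DAG, cut into $b$ blocks, whose first vertex $s$ reaches all others.}
\KwOut{The distances from $s$.}
$Q\leftarrow12N$; multiply all weights by $Q$; $\pi(\cdot)\leftarrow0$; $\Gamma\leftarrow QNW$\;
\While{$\Gamma\ge Q$}{
  in parallel, add to each block an $(\alpha,h)$-hopset for the weights $w_\pi$, for this step only\label{l:hop}\;
  $\eta\leftarrow\lfloor\Gamma/(2b(h+1))\rfloor$\;
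  give each arc or shortcut of reduced weight $c$ the length $\lfloor c/\eta\rfloor+1$\;
  $f(v)\leftarrow\min\{\Gamma,\ \eta\cdot(\text{least length of a path from $s$ to $v$})\}$ for all $v$\label{l:f}\;
  $g(v)\leftarrow\min\{f(u)/\alpha+d_\pi(u,v):\blk(u)=\blk(v)\}$ for all $v$\label{l:g}\;
  $\pi(v)\leftarrow\pi(v)+\lceil g(v)-\blk(v)(h+1)\eta/\alpha\rceil$ for all $v$\label{l:pi}\;
  $\Gamma\leftarrow\lfloor(1-\frac1{2\alpha})\Gamma\rfloor$\;
}
\Return{$\lceil\pi(\cdot)/Q\rceil$}
\end{algorithm}

\begin{theorem}[Correctness and number of steps]\label{thm:steps}
Algorithm~\ref{alg:main} returns the exact distances after $O(\alpha\log N)$ steps.
\end{theorem}

\begin{theorem}[Work and depth]\label{thm:dag}
For every fixed $\eps>0$, \sssp on an ordered DAG with $N$ vertices, $M\ge N-1$ arcs
and integer weights in $[0,N^{O(1)}]$ can be solved deterministically in
$O(MN^\eps)$ work and $O((N^4M)^{1/6}N^\eps)$ depth.
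\end{theorem}

The proofs are in Sections~\ref{sec:steps} and~\ref{sec:cost}.

\subsection{Number of Steps}\label{sec:steps}

\begin{lemma}\label{lem:step}
If a step starts with a potential of gap at most $\Gamma$, it ends with a potential
of gap at most $(1-\frac1{2\alpha})\Gamma$.
\end{lemma}

\begin{proof}
Since $b(h+1)\le6N$ and $\Gamma\ge12N$, we have $\eta\ge1$. For an arc of reduced
weight $c$, the product of $\eta$ and its length lies in $[c,c+\eta]$. Hence
$f(v)\ge d_\pi(s,v)$, and $f(v)\le f(u)+w_\pi(u,v)+\eta$ on every arc. For $u$ and
$v$ in one block, the hopset gives $f(v)\le f(u)+\alpha\,d_\pi(u,v)+h\eta$. Therefore
\begin{equation}\label{eq:g}
f(v)/\alpha-h\eta/\alpha\ \le\ g(v)\ \le\ f(v)/\alpha .
\end{equation}

Let $\sigma=(h+1)\eta/\alpha$ and $\psi(v)=g(v)-\sigma\blk(v)$. Then $\psi(s)=0$.
On an arc inside a block, $g(v)\le g(u)+w_\pi(u,v)$ by the definition of $g$. On an
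arc between blocks, \eqref{eq:g} gives
\[
g(v)\le\frac{f(u)+w_\pi(u,v)+\eta}{\alpha}\le g(u)+w_\pi(u,v)+\sigma,
\]
and $\blk(v)\ge\blk(u)+1$. In both cases $\psi(v)\le\psi(u)+w_\pi(u,v)$, so
$\pi+\lceil\psi\rceil$ is a potential by~\eqref{eq:round}. Finally,
\[
\psi(v)\ge f(v)/\alpha-b\sigma\ge d_\pi(s,v)/\alpha-\Gamma/(2\alpha).
\]
The new reduced distance of $v$ is thus at most
$(1-\frac1\alpha)d_\pi(s,v)+\frac{\Gamma}{2\alpha}\le(1-\frac1{2\alpha})\Gamma$.
\end{proof}

Gaps are integers, so $\Gamma$ bounds the gap throughout. It falls from $N^{O(1)}$
to below $Q$ in $O(\alpha\log N)$ steps. At that point $\pi(v)$ lies in
$(Q\,d(s,v)-Q,\;Q\,d(s,v)]$, where $d$ is the original distance. This proves
Theorem~\ref{thm:steps}.

\subsection{Work and Depth}\label{sec:cost}

The gap is always $N^{O(1)}$, so the reduced weights are too. In
Lines~\ref{l:hop} and~\ref{l:g}, one processor handles each block; Line~\ref{l:g}
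is a single scan in topological order. These lines take $O(MN^\eps)$ work and
$O(N^\eps kM/N)$ depth.

In Line~\ref{l:f} all lengths are positive integers, and we need to search only to
length $\Gamma/\eta=O(bh)$. Keep the tentative distances in a search tree. In
substep $i$, extract the vertices at distance $i$ and relax their arcs in parallel.
Each arc is relaxed once, so this takes $\ot(MN^\eps)$ work and
$\ot(bh)=\ot(N^{1+\eps}/k^{1/5})$ depth.

By the choice of $k$, both $kM/N$ and $N/k^{1/5}$ are $O((N^4M)^{1/6})$. Multiplying
by the $O(\alpha\log N)$ steps and rescaling $\eps$ proves Theorem~\ref{thm:dag}.

\subsection{Undirected Graphs}\label{sec:undirected}

Let $G$ be connected and undirected with positive integer weights, and let $\pi$
be a potential of gap at most $n^2$. We show how to halve the gap. The idea is to
order the vertices by $\pi$. A path that fails to advance in this order pays for it
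in reduced weight, so we can afford to approximate those parts of the path.

Set $T=4\lceil\log_2n\rceil+4$, $X=Tn^2$ and $\delta=1/(16T)$, so that $X<2^T$.
Apply Fact~\ref{fact:em} to $G$ with its weights capped at $9X$. Keep the shortcuts
lighter than $9X$ and round their weights down. Distances are integers, and those
below $9X$ are unaffected by the cap, so these are shortcuts of $G$. Call the
augmented graph $G^+$. Then $\pi$ is a potential of $G^+$, and any two vertices at
distance at most $4X$ are joined in $G^+$ by a path with at most $\beta$ edges and
stretch at most $1+\delta$.

We build an ordered DAG $\mathcal D$. It contains every vertex $v$ of $G$. It also
contains a copy $(v,x,\tau,i)$ for each power of two $1\le x<2X$, each multiple
$\tau$ of $x$ with $|\pi(v)-\tau|\le5x$, and each $0\le i\le\beta$. We count $v$ as a
copy of itself. The following arcs are present whenever both ends exist and the
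weight is at most $2X$:
\begin{itemize}
\item $v\to(v,x,\tau,0)$ of weight $0$, if $\pi(v)\le\tau$;
\item $(u,x,\tau,i)\to(v,x,\tau,i+1)$ of weight $w_\pi(u,v)$ for each arc $(u,v)$ of
$G^+$, and of weight $0$ for $u=v$;
\item $(u,x,\tau,\beta)\to v$ of weight $w_\pi(u,v)$, for each arc $(u,v)$ of $G$ with
$\pi(v)>\tau$.
\end{itemize}
Give $v$ the key $(\pi(v),-1)$ and $(v,x,\tau,i)$ the key $(\tau,i)$. Sorting the keys
lexicographically yields a topological order. The DAG has $\ot(n)$ vertices and
$\ot(mn^\eps)$ arcs. Let $\hat d(u,v)$ be the least weight of a path in $\mathcal D$
from $u$ to any copy of $v$.

\begin{lemma}\label{lem:unroll}
Always $\hat d(u,v)\ge d_\pi(u,v)$. If $d_\pi(u,v)\le X$, then
$\hat d(u,v)\le(1+4\delta)\,d_\pi(u,v)$.
\end{lemma}

\begin{proof}
A path in $\mathcal D$ projects to a walk in $G^+$ of the same reduced weight, which
gives the first claim. For the second, we follow a shortest path $P$ from $u$ to $v$.
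Suppose that we have reached a vertex $a$ of $P$. For a power of two $x$, let $\tau_x$
be the least multiple of $x$ that is at least $\pi(a)$. Let $P_x$ be the longest
subpath of $P$ starting at $a$ on which $\pi\le\tau_x$. Then $P_{x/2}$ is a prefix of
$P_x$, and
\begin{equation}\label{eq:back}
w_\pi(P_x)\ge w(P_x)-(x-1).
\end{equation}
Choose the least $x$ with $w(P_x)\le2x$. By~\eqref{eq:back} every $x\ge X$ qualifies,
so $x<2X$. If $x=1$, then $w_\pi(P_x)\ge w(P_x)$. If $x>1$, then $w(P_{x/2})>x$, so
$w_\pi(P_x)\ge w_\pi(P_{x/2})>x/2$. Either way, $w(P_x)\le4w_\pi(P_x)$.

Replace $P_x$ by a path in $G^+$ with at most $\beta$ edges and weight at most
$(1+\delta)w(P_x)\le4x$. The reduced weight grows by at most $4\delta\,w_\pi(P_x)$.
A potential changes by at most $w(e)$ across an undirected edge $e$, so every vertex
of the new path has $|\pi-\tau_x|\le5x$. We can therefore follow it through the copies
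$(\cdot,x,\tau_x,\cdot)$. If $P_x$ ends at $v$, we are done. Otherwise the next arc of $P$
enters a vertex with $\pi>\tau_x$, so we take an arc of the third kind and repeat.
The total weight is at most $(1+4\delta)d_\pi(u,v)\le2X$, so none of the arcs used was
omitted for being too heavy.
\end{proof}

Approximate distances need not satisfy the triangle inequality. We enforce it with a
version of the iterated smoothing of Rozho\v{n} et al.~\cite{RHMGZ}. Let $f_0(s)=0$
and $f_0(v)=X$ for $v\ne s$. For $j=1,\dots,T$ let
\[
f_j(v)=\min_u\bigl\{f_{j-1}(u)+(T+j)\,\hat d(u,v)\bigr\}.
\]
Each $f_j$ takes integer values in $[0,X]$ and has $f_j(s)=0$. It is computed by one
call to Theorem~\ref{thm:dag}: multiply the weights of $\mathcal D$ by $T+j$, and add a
new source with an arc of weight $f_{j-1}(u)$ to each $u$.

\begin{lemma}\label{lem:halve}
The function $\pi+\lceil f_T/(2T)\rceil$ is a potential whose gap is at most half that
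of $\pi$.
\end{lemma}

\begin{proof}
We show by induction that, for all $u$ and $v$,
\[
f_j(v)\ge T\,d_\pi(s,v)
\qquad\text{and}\qquad
f_j(v)\le f_j(u)+(T+j)\,d_\pi(u,v)+X/2^j .
\]
Both hold for $j=0$, as the gap is at most $n^2$. For $j\ge1$ let
$g(v)=\min_u\{f_{j-1}(u)+(T+j)d_\pi(u,v)\}$. Then $f_j(v)\ge g(v)\ge T\,d_\pi(s,v)$.
If $u^*$ attains the minimum for $v$, then
\[
f_{j-1}(u^*)+(T+j)d_\pi(u^*,v)\le f_{j-1}(v)
\le f_{j-1}(u^*)+(T+j-1)d_\pi(u^*,v)+X/2^{j-1}.
\]
So $d_\pi(u^*,v)\le X/2^{j-1}$, and Lemma~\ref{lem:unroll} gives
$f_j(v)\le g(v)+2T\cdot4\delta\cdot X/2^{j-1}=g(v)+X/2^j$. The induction step follows
because $g(v)\le g(u)+(T+j)d_\pi(u,v)$ and $g(u)\le f_j(u)$.

For $j=T$ the additive term is below $1$ and everything else is an integer, so
$f_T(v)\le f_T(u)+2T\,d_\pi(u,v)$. Now apply~\eqref{eq:round} to $\psi=f_T/(2T)$, which
satisfies $\psi(v)\ge d_\pi(s,v)/2$.
\end{proof}

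\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use bit scaling~\cite{Gabow}. Let $d_i$ be the distance from $s$ under the weights
$w_i=\lfloor w/2^i\rfloor$. For $i=\lceil\log_2(L+1)\rceil$ it is zero. Given $d_{i+1}$,
consider the positive weights $w'=nw_i+1$. Since $2w_{i+1}\le w_i\le2w_{i+1}+1$, the
function $2n\,d_{i+1}$ is a potential for $w'$ with gap at most $(n-1)(n+1)<n^2$.
After $O(\log n)$ applications of Lemma~\ref{lem:halve}, each with a fresh
$\mathcal D$, the gap is zero and we have the distances $d'$ under $w'$. Then
$d_i=\lfloor d'/n\rfloor$.

In total we make $O(\log L\log^2n)$ calls to Theorem~\ref{thm:dag}, on DAGs with
$\ot(n)$ vertices, $\ot(mn^\eps)$ arcs and polynomially bounded weights. Building each
DAG takes $\ot(mn^\eps)$ work and polylogarithmic depth. After rescaling $\eps$, the
work is $O(mn^\eps\log L)$ and the depth is $O((n^4m)^{1/6}n^\eps\log L)$. If
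$m\le n^{5/4}$, then $(n^4m)^{1/6}\le n^{7/8}$. Otherwise we use Fact~\ref{fact:dense}
with $\rho=n^{1/8}$ instead.
\end{proof}

\section{Shortcuts and Preprocessing}\label{sec:short}

It remains to supply the hopsets of Line~\ref{l:hop}. Every algorithm in this section
is sequential and deterministic.

\begin{theorem}\label{thm:hop}
Fix $\eps>0$. Given an ordered DAG $G$ with $k\le N$ vertices and integer weights in
$[0,N^{O(1)}]$, an $(N^\eps,\,k^{4/5}N^\eps)$-hopset can be computed in
$O(|G|N^\eps)$ time.
\end{theorem}

Let $\theta<1/5$ be a small positive constant, to be chosen from $\eps$, and set
\[
K=\lceil N^\theta\rceil,\qquad
J=2^{\lceil\sqrt{\log_2N}\rceil},\qquad
p=64KJ,\qquad
\kappa=K^4J^7 .
\]
Note that $J=K^{o(1)}$. In bounds of the form $K^{O(1)}$, the exponent is an absolute
constant. Until Section~\ref{sec:rec}, $G$ has $k\ge K^6$ vertices, and
$\Lambda\in[0,N^{O(1)}]$ is an integer threshold.

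\begin{definition}[Separated and linked families]
A \defn{family} is a sequence of $K$ nonempty vertex sets $S_1<\dots<S_K$. It is
\defn{separated} if $d(S_i,S_j)>\Lambda$ for all $i<j$. It is \defn{linked} if it comes
with \defn{pivots} $z_1,\dots,z_{K-1}$ such that $d(x,z_i)$ and $d(z_i,y)$ are at most
$3KJ\Lambda$ whenever $x\in S_i$, $y\in S_j$ and $i<j$.
\end{definition}

We first show how to find a family of large sets of one of these two kinds. We then use
such families to split the graph.

\subsection{Growing Hubs}

Minimum-cost flow enters only through the following lemma.

\begin{lemma}\label{lem:assign}
Given disjoint vertex sets $X_1,\dots,X_q$, a target set $Y$ and a quota
$t\le N^{O(1)}$, we can find in $|G|^{1+o(1)}$ time disjoint sets
$Y_1,\dots,Y_q\subseteq Y$, each of size at most $t$, such that:
\begin{enumerate}
\item[(a)] $d(X_i,y)\le\Lambda$ for all $y\in Y_i$;
\item[(b)] if $|Y_i|<t$, then every $y\in Y$ with $d(X_i,y)\le\Lambda$ lies in
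$Y_1\cup\dots\cup Y_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add nodes $o,o_1,\dots,o_q$. Add arcs $o\to o_i$ of capacity $t$ and arcs $o_i\to x$ for
$x\in X_i$, all of cost $0$. An arc of $G$ costs twice its weight. For $y\in Y$, add an arc
$y\to o$ of capacity $1$ and cost $-(2\Lambda+1)$. All other capacities are $|Y|$.
Compute an optimal integral circulation by Fact~\ref{fact:flow}.

Since $G$ is acyclic, the circulation decomposes into unit cycles through $o$. Put $y$ in
$Y_i$ if its cycle uses $o_i$. No cycle has positive cost, since it could be removed, and
this gives (a). If (b) failed, we could add a cycle of negative cost. To find the
decomposition, scan the vertices in order and keep the units of flow on each arc as a list
stored in a balanced tree. Each vertex concatenates its incoming lists and splits the
result among its outgoing arcs, at a cost of $O(\log N)$ per arc.
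\end{proof}

A \defn{hub of rank $j$} in a vertex set $A$ is a triple $(z,B_z,F_z)$ with $z\in A$,
$B_z,F_z\subseteq A$ and $|B_z|=|F_z|=J^j$, such that $d(x,z)\le j\Lambda$ for all
$x\in B_z$ and $d(z,y)\le j\Lambda$ for all $y\in F_z$. A \defn{system} is a collection of
hubs of equal rank in which the sets $B_z$ are pairwise disjoint and so are the sets
$F_z$. Its \defn{mass} is $\sum_z|F_z|$. Since $J^j\le N$, every rank satisfies
$j\le\log_2J$. In particular $j\le J$ and $4^j\le J^2$.

\begin{lemma}\label{lem:hubs}
Given a nonempty vertex set $A$, in $|G|K^{O(1)}$ time we can find either
\begin{enumerate}
\item[(i)] a separated family in $A$ whose sets have size at least $|A|/(J^2p^2)$, or
\item[(ii)] a system in $A$ with fewer than $p$ hubs and mass at least $|A|/J^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a system of $q$ hubs of rank $j$ and mass $\mu=qJ^j\ge|A|/4^j\ge|A|/J^2$. We
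start with the hubs $(z,\{z\},\{z\})$ for $z\in A$. If $q<p$, we return (ii).

Otherwise, divide the hubs into $p$ batches of at most $2q/p$ hubs each. Form the pools
$Y^+=\bigcup F_z$ and $Y^-=\bigcup B_z$. For each batch in turn, apply
Lemma~\ref{lem:assign} to the sets $F_z$ of the batch, with target $Y^+$ and quota
$J^{j+1}$. Apply it also in the reversed graph to the sets $B_z$, with target $Y^-$ and the
same quota. A hub that fills both quotas is \emph{promoted}: its two new sets form, with
$z$, a hub of rank $j+1$, and they are removed from their pools. Nothing else leaves the
pools. The promoted hubs form a system. If its mass is at least $\mu/4$, we continue with
it.

Suppose that its mass is less than $\mu/4$. Then fewer than $q/4$ hubs were promoted, so at
least $3q/8$ hubs missed their quota in the same direction. By symmetry, say it is the
forward direction. Let $Y$ consist of the vertices of the final pool $Y^+$ that lie in the
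set $F_z$ of such a hub. Then $|Y|\ge3\mu/8-\mu/4=\mu/8$. Color each vertex of $Y$ by the
batch of its hub.

Let $S\subseteq Y$ have a single color. All of $Y$ was in the pool when that batch was
processed. By Lemma~\ref{lem:assign}(b), every $y\in Y$ with $d(S,y)\le\Lambda$ was
assigned to some hub in the forward call for that batch. The number of such $y$ is
therefore at most
\begin{equation}\label{eq:few}
J^{j+1}\cdot2q/p=\mu/(32K).
\end{equation}

Now repeat the following for $i=1,\dots,K$. Take the earliest $\lceil\mu/(64K)\rceil$
vertices remaining in $Y$, and let $S_i$ be the largest color class among them. Delete
these earliest vertices from $Y$, along with every $y$ such that $d(S_i,y)\le\Lambda$.
Since $\mu\ge p\ge64K$, we have $\lceil\mu/(64K)\rceil\le\mu/(32K)$.
By~\eqref{eq:few}, each round deletes at most $\mu/(16K)$ vertices, so $Y$ never runs out.
The sets $S_1<\dots<S_K$ are separated, and each has size at least
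$\mu/(64Kp)\ge|A|/(J^2p^2)$. The whole procedure makes $O(pJ)$ calls to
Lemma~\ref{lem:assign}.
\end{proof}

\subsection{Finding a Family}

The next lemma is an algorithmic, distance-bounded analogue of the multipartite Dilworth
theorem of Fox and Pham~\cite{FP}. Its proof borrows their idea of looking for a chain of
large intervals.

\begin{lemma}\label{lem:family}
Given a vertex set $A$ with $|A|\ge k/K$, in $|G|K^{O(1)}$ time we can find a separated or
linked family in $A$ whose sets have size at least $k/\kappa$.
\end{lemma}

\begin{proof}
Each $u\in A$ stores a pointer to a sequence, initially empty, of the form
\[
S_1<z_1<S_2<z_2<\dots<S_\ell<z_\ell\le u .
\]
Here each $S_i\subseteq A$ has size at least $k/\kappa$. Every $x\in S_i$ satisfies
$d(x,z_i)\le J\Lambda$, and also $d(z_{i-1},x)\le2J\Lambda$ if $i\ge2$. If $\ell\ge1$, then
$d(z_\ell,u)\le J\Lambda$. We call $\ell$ the \emph{height} of $u$. By the triangle
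inequality, a sequence of height $K$ is a linked family, and we stop if one appears.

Otherwise, let $A'$ be the largest set of vertices of equal height, so $|A'|\ge k/K^2$.
Apply Lemma~\ref{lem:hubs} to $A'$. If it returns a system, let $A''$ be the union of the
sets $F_z$ of that system, so $|A''|\ge k/(K^2J^2)$, and apply the lemma again to $A''$. If
either call returns a separated family, we output it. Its sets have size at least
\[
\frac{k}{K^2J^4p^2}=\frac{k}{4096\,K^4J^6}\ \ge\ \frac k\kappa+2,
\]
where we use $k\ge K^6$ and that $N$ is large.

If both calls return systems, take any hub $(z',B',F')$ of the second. Then
$|B'|=|F'|\ge k/(K^2J^4p)$. Fewer than $p$ sets $F_z$ of the first system cover $B'$, so one
of them has $|B'\cap F_z|\ge k/(K^2J^4p^2)$. Let $S=(B'\cap F_z)\setminus\{z,z'\}$. Then
$|S|\ge k/\kappa$ and $z<S<z'$. Every $x\in S$ has $d(z,x)\le J\Lambda$ and
$d(x,z')\le J\Lambda$.

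Give every $u\in F'$ the sequence of $z$, extended by $S$ and $z'$. The required bounds hold,
because the last pivot of the sequence of $z$, if there is one, is within distance $J\Lambda$
of $z$. Since $z$ and $F'$ lie in $A'$, the height of each $u\in F'$ rises by one. The sum of
the heights is at most $Kk$, so we stop within $K^3J^4p$ iterations.
\end{proof}

\subsection{Splitting the Graph}

\begin{lemma}\label{lem:split}
Given an integer $D\in[0,N^{O(1)}]$, in $|G|K^{O(1)}$ time we can compute a set of shortcuts
and a collection $\mathcal U$ of induced subgraphs of $G$. Each member of $\mathcal U$ has at
most $3k/K$ vertices, and their total size is at most $2|G|$. Moreover, every path $P$ of
weight at most $D$ can be replaced by a path with the same ends that consists of:
\begin{enumerate}
\item[(a)] at most $2\kappa+1$ disjoint subpaths of $P$, lying in distinct members of
$\mathcal U$ whose numbers of vertices sum to at most $3k/K$; and
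\item[(b)] at most $4\kappa$ further arcs, each a shortcut or an arc of $P$, where the
shortcuts weigh at most $K^{11}D/2$ in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $Z=8\kappa K$ and $\Lambda=(2Z+1)D$.

\emph{Families.} Start with $A=V$. While $|A|\ge k/K$, find a family by
Lemma~\ref{lem:family}, trim its sets to exactly $\lceil k/\kappa\rceil$ vertices, and remove
them from $A$. Distances are always measured in all of $G$. We obtain at most $\kappa$ sets
in total. A choice of one set from each family covers at most $k/K$ vertices, and fewer than
$k/K$ vertices lie in no set. For each pivot $z$, add the shortcuts $(x,z)$ and $(z,x)$,
weighted by the exact distance, for all $x\neq z$ for which that distance is finite.

\emph{Subgraphs.} Each set $S$ defines two \emph{labels}, $\lambda(x)=d(S,x)$ and
$\lambda(x)=d(x,S)$, both computable in linear time. Start with $\mathcal U=\{G\}$ and process
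the labels one at a time. For a label $\lambda$, choose a radius
$r\in\{0,D,\dots,(Z-1)D\}$. Replace each member by its \emph{inside}, induced by the vertices
with $\lambda\le r+D$, and its \emph{outside}, induced by the vertices with $\lambda>r$.
Discard empty members.

An occurrence of a vertex is duplicated only if its label lies in $(r,r+D]$, and an occurrence
of an arc only if the label of its tail does. These $Z$ intervals are disjoint. Hence fewer than
$Z/2$ radii duplicate more than a $2/Z$ fraction of the vertex occurrences, and likewise for
arcs. We choose a radius that does neither. Over all labels, both counts grow by a factor of at
most $(1+2/Z)^{2\kappa}\le1+1/K$. This gives the bound on the total size. Since every vertex
occurs at least once, it also shows that distinct members $U_1,\dots,U_t$ satisfy
\begin{equation}\label{eq:union}
\sum_i|V(U_i)|\ \le\ \Bigl|\bigcup_iV(U_i)\Bigr|+k/K .
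\end{equation}

Call a member \emph{near} $S$ if it is on the inside for both labels of $S$. All vertices $x$ of
such a member have $d(S,x)\le ZD$ and $d(x,S)\le ZD$. A member that contains a vertex of $S$ is
near $S$, because that vertex has both labels equal to $0$.

\emph{Cutting the path.} For a label $d(S,\cdot)$ with radius $r$, assign $P$ to the inside from
its first vertex with $\lambda\le r$ onward, and to the outside before that. For a label
$d(\cdot,S)$, assign $P$ to the inside up to its last vertex with $\lambda\le r$, and to the
outside after that. If there is no such vertex, all of $P$ goes to the outside. Since
$w(P)\le D$, every vertex assigned to the inside has $\lambda\le r+D$. Each label changes side at
most once along $P$. So $P$ falls into at most $2\kappa+1$ \emph{pieces}, joined by single arcs
and lying in distinct members. We call a piece near $S$ if its member is.

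Suppose that one piece is near $S_i$, and that the same piece or a later one is near a different
set $S_j$ of the same family. Let $x$ and $y$ be the first vertices of these pieces. There is a
walk from $S_i$ through $x$ and $y$ to $S_j$ of weight at most $ZD+D+ZD=\Lambda$. Hence $i<j$,
and the family is not separated, so it is linked. The two pieces are distinct, for otherwise the
same argument would give $j<i$. Furthermore, $d(x,z_i)$ and $d(z_i,y)$ are at most
$ZD+3KJ\Lambda$. We can thus \emph{jump} from $x$ to $y$ using at most two shortcuts.

\emph{Rerouting.} Begin at the first piece. If a jump to a later piece is possible from the
current piece, take it. If not, \emph{keep} the current piece, traverse it, and follow the arc of
$P$ to the next piece, if there is one. There are at most $2\kappa$ moves between pieces, each
using at most two arcs. The jumps weigh
$O(\kappa KJ\Lambda)=O(\kappa^2K^2JD)\le K^{10+o(1)}D$ in total. This proves (b).

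No jump is possible from a kept piece, so the kept pieces are near at most one set of each family.
Their members therefore contain only vertices of these sets and vertices that lie in no set, at
most $2k/K$ in all. With~\eqref{eq:union}, this proves (a). Finally, we discard the members with
more than $3k/K$ vertices, since by (a) no path uses them.
\end{proof}

\subsection{The Recursion}\label{sec:rec}

\begin{proof}[Proof of Theorem~\ref{thm:hop}]
If $k<K^6$, add a shortcut of exact weight for every reachable pair. This takes $O(|G|K^6)$ time.
Otherwise apply Lemma~\ref{lem:split} for $D=0$ and for each power of two $D$ up to twice the total
weight of $G$, and recurse on all members of all the resulting collections. A shortcut of a subgraph
is a shortcut of $G$, and we output them all.

The number of vertices falls by a factor of $K/3$ per level, so there are $O(1/\theta)$ levels. The
total size grows by a factor of $O(\log N)$ per level. The running time is thus
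$\ot(|G|K^{O(1)})$.

Let $\gamma=4/5+\theta$. We claim that if at most $j$ levels of recursion lie below $G$, then every
path $P$ in $G$ has a replacement with at most $k^\gamma$ arcs and weight at most
$(1+jK^{11})w(P)$. This is clear when $k<K^6$. Otherwise, take the least $D\ge w(P)$ that we tried,
so that $D\le2w(P)$. Reroute $P$ by Lemma~\ref{lem:split}, and replace the subpaths in (a)
inductively. The new shortcuts add at most $K^{11}w(P)$, which gives the weight bound. By concavity,
the number of arcs is at most
\[
4\kappa+(2\kappa+1)^{1-\gamma}(3k/K)^\gamma .
\]
The first term is $K^{4+o(1)}\le k^\gamma/2$, as $k\ge K^6$. The second is
$K^{4-5\gamma+o(1)}k^\gamma=K^{-5\theta+o(1)}k^\gamma\le k^\gamma/2$. This proves the claim.

The result is a $(K^{12},\,k^{4/5}N^\theta)$-hopset. Taking $\theta$ to be a sufficiently small
multiple of $\eps$ completes the proof.
\end{proof}

\section{Prior and Related Work}

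\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{llll}
\toprule
\textbf{Algorithm}&\textbf{Work}&\textbf{Depth}&\textbf{Weights}\\
\midrule
\multicolumn{4}{l}{\emph{Tradeoffs based on nearest neighbors}}\\
Spencer~\cite{Spencer}&$\ot((m+n\rho^2)\log L)$&$\ot(\frac n\rho\log L)$&real\\
Shi and Spencer~\cite{SS}&$\ot(m+n\rho^2)$ or $\ot(m\rho+\rho^3)$&$\ot(n/\rho)$&real\\
Blelloch et al.~\cite{BGST}, $\rho\le\sqrt n$&$\ot(m+n\rho^2)$&$\ot(\frac n\rho\log L)$&real\\
Hair et al.~\cite{HLLZ}&$m^{1+o(1)}+n^{1+o(1)}\rho^2$&$\ot(n/\rho)$&real\\
\midrule
\multicolumn{4}{l}{\emph{Randomized hopsets}}\\
Cao and Fineman~\cite{CF}; Rozho\v{n} et al.~\cite{RHMGZ}&$\ot(m\log L)$&$n^{1/2+o(1)}\log L$&integer\\
\midrule
\multicolumn{4}{l}{\emph{Deterministic hopsets}}\\
\textbf{This work}&$O(mn^\eps\log L)$&$O((n^4m)^{1/6}n^\eps\log L)$&integer\\
\bottomrule
\end{tabular}
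\caption{Bounds for exact \sssp on undirected graphs, preprocessing included.}
\label{tab:bounds}
\end{table}

Table~\ref{tab:bounds} lists the bounds closest to ours. The tradeoffs in its first group start
from the $\rho$ nearest neighbors of each vertex, which already take $n\rho$ space to write down.
Karczmarz, Nadara and Soko{\l}owski~\cite{KNS} and then Hair et al.~\cite{HLLZ} extended this
approach to directed graphs with no dependence on $L$. On the practical side,
$\Delta$-stepping~\cite{MS} and later stepping algorithms~\cite{DGSZ} perform well, but do not
improve these worst-case tradeoffs. For approximate distances in undirected graphs, deterministic
algorithms with polylogarithmic depth are known~\cite{EM,RGHZL}.

The randomized algorithms descend from the work of Fineman~\cite{Fin}, Jambulapati, Liu and
Sidford~\cite{JLS}, and Cao, Fineman and Russell~\cite{CFR}. Ashvinkumar et al.~\cite{ABPS} have
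since lowered the depth below $\sqrt n$ on non-sparse graphs. These algorithms label vertices by
searches from random pivots and recurse on the label classes. Lemma~\ref{lem:split} follows that
pattern, and its overlapping boundaries correspond to the fringe vertices of~\cite{CFR}. What is new
there is the deterministic choice of the sets from which to search. Fox and Pham~\cite{FP} proved
that every partial order contains $K$ large sets that are either totally ordered or pairwise
incomparable. We cannot use their theorem directly, since the relation $d(u,v)\le\Lambda$ is not
transitive and is too large to list.

Minimum-cost flow has been used before to build shortcuts, by way of chain covers~\cite{KP,Cac}.
This leads to fast deterministic sequential constructions with hop bound about $\sqrt n$ for
reachability; see Bals et al.~\cite{Bals}. Such shortcuts do not preserve distances, because a chain
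can be far heavier than the path that it replaces. We know of no earlier deterministic construction
of a distance-approximating hopset for DAGs with the guarantees of Theorem~\ref{thm:hop}.

Several other ingredients are also adapted from earlier work. Searching with rounded weights and
improving a potential in rounds go back to Klein and Subramanian~\cite{KS} and Gabow~\cite{Gabow}.
Lemma~\ref{lem:halve} adapts~\cite{RHMGZ}. Haeupler, Jiang and Saranurak build hopsets on intervals
of a topological order~\cite{HJS1}, and reduce distance problems to DAGs made of vertex
copies~\cite{HJS2}. Section~\ref{sec:undirected} gives a direct reduction of this kind for undirected
graphs.

\section{Conclusion}

Exact shortest paths in undirected graphs with integer weights can be computed without randomness in
$O(mn^\eps\log L)$ work and $O(n^{7/8+\eps}\log L)$ depth, and the depth improves to
$O(n^{5/6+\eps}\log L)$ on sparse graphs. Because the algorithm relies on almost-linear-time
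minimum-cost flow, it is of theoretical interest, and we have not implemented it. Three questions
remain open: whether the randomized depth $n^{1/2+o(1)}$ can be matched, whether the result extends to
directed graphs that come with no order, and whether it holds for arbitrary real weights.

\end{document}
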